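\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\cH{\mathcal H}
\def\bH{\mathbf H}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cR{\mathcal R}
\def\p{\partial}
\def\la{\lambda}
\def\ve{\varepsilon}
\def\dv{\operatorname{div}}
\def\curl{\operatorname{curl}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\title[Rough solutions in physical vacuum]{Well-posedness below the Lipschitz threshold for the moving-boundary 3-D compressible Euler equations in physical vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove well-posedness for the 3-D compressible Euler equations with a physical vacuum boundary and pressure $\rho^\gamma$, $\gamma>1$, for initial velocities which need not be Lipschitz. In the weighted Sobolev scale $\bH^s$ of this problem, the previously known range is $s>a+5$, where $a=1/(\gamma-1)$. We extend it to $s>a+\frac{19}4$ for data with H\"older continuous vorticity; every datum in the earlier range has such vorticity. The solutions keep their initial regularity, depend continuously on the data, and are unique among all weak solutions obeying the energy inequality. We also prove that, with no condition on the vorticity, the problem is ill-posed for $a+4<s\le a+5$. Thus $a+5$ is the exact threshold for general data.
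\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{The compressible Euler equations}
A polytropic gas with density $\rho\ge0$, velocity $v$, and exponent $\gamma>1$ is governed by
\begin{equation}\label{euler}
\rho_t+\dv(\rho v)=0,\qquad (\rho v)_t+\dv(\rho v\otimes v)+\nabla\rho^\gamma=0 .
\end{equation}
Set $\kappa=\gamma-1$, $a=1/\kappa$, and $D_t=\p_t+v\cdot\nabla$, and let $r=\frac\gamma\kappa\rho^\kappa$ be the enthalpy. In the gas domain $\Omega(t)=\{\rho>0\}$, whose boundary $\Gamma(t)$ moves with velocity $v$, the pair $u=(r,v)$ solves
\begin{equation}\label{rv}
D_tr+\kappa r\dv v=0,\qquad D_tv+\nabla r=0 .
\end{equation}
An \emph{admissible weak solution} is a distributional solution of \eqref{euler} on $[0,T]\times\R^3$ such that $(\rho,\rho v)$ is weakly continuous in time, the mass is bounded, and the energy $\int(\frac12\rho|v|^2+a\rho^\gamma)\,dx$ never exceeds its finite initial value. Nothing is assumed about its support.

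\subsection{Physical vacuum}
Let $d(x)=\operatorname{dist}(x,\R^3\setminus\Omega)$. The squared sound speed is $\kappa r$, and the physical vacuum condition asks that it be comparable to $d$. We say that the \emph{geometry is bounded by $M$} if $\Omega\subset B(0,M)$, if in each ball of radius $1/M$ centered on $\Gamma$ the set $\Omega$ is the region above a graph with Lipschitz constant at most $M$, and if $M^{-1}d\le r\le Md$ in $\Omega$.

\subsection{The weighted Sobolev spaces}
For even $n\ge0$ set
\[
\|(q,w)\|_{\cH^n(\Omega)}^2=\sum_{k\le n}\int_\Omega d^{\,n+a-1}\bigl(|\nabla^kq|^2+d\,|\nabla^kw|^2\bigr)\,dx,
\]
and define $\cH^s$ for real $s\ge0$ by interpolation. These are the spaces of Ifrim and Tataru \cite{IT}, who write $s=2k$. Hardy's inequality gives
\begin{equation}\label{embed}
\cH^s\subset H^{(s-a+1)/2}\times H^{(s-a)/2}\qquad(s>a+4).
\end{equation}
The exponent $s=a+4$ is scale invariant, and $\cH^s$ controls $\|\nabla v\|_{L^\infty}$ only when $s>a+5$.

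Let $\bH^s(M)$ be the set of pairs $u=(r,v)$ whose geometry and $\cH^s(\Omega)$-norm are bounded by $M$, and let $\bH^s=\bigcup_M\bH^s(M)$. Following \cite{IT}, we say that $u_n\to u$ in $\bH^s$ if all these pairs lie in one $\bH^s(M)$, if $r_n\to r$ uniformly after extension by zero, and if for each $\ve>0$ there is $\phi\in C_c^\infty(\R^3)$ with
\[
\|u-\phi\|_{\cH^s(\Omega)}+\limsup_n\|u_n-\phi\|_{\cH^s(\Omega_n)}\le\ve .
\]

\subsection{Main result}

\begin{theorem}[Existence, uniqueness, and continuous dependence]\label{main}
Let $\gamma>1$,
\[
s>a+\tfrac{19}4,\qquad 0<2\alpha<\min\{s-a-\tfrac{19}4,\ \tfrac14\}.
\]
For each $M$ there are $T>0$ and $M'$ such that the following holds whenever $u_0\in\bH^s(M)$ and $\|\curl v_0\|_{C^\alpha}\le M$.
\begin{enumerate}
\item There is a solution $u\in C([0,T];\bH^s)$ of \eqref{rv} with $u(0)=u_0$, $u(t)\in\bH^s(M')$, and
\[
\sup_{[0,T]}\|\curl v\|_{C^\alpha}+\int_0^T\bigl(\|\nabla v\|_{C^\alpha}^2+\|\nabla r\|_{C^{1/2+\alpha}}^2\bigr)dt\le M' .
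\]
\item Every admissible weak solution with the same data coincides with it.
\item If $u_{0,n}$ satisfy the same hypotheses, $u_{0,n}\to u_0$ in $\bH^s$, and $t_n\to t$, then $u_n(t_n)\to u(t)$ in $\bH^s$.
\end{enumerate}
\end{theorem}

When $s>a+5$, the vorticity hypothesis holds for small $\alpha$ by \eqref{embed}. When $s\le a+5$, it cannot be removed.

\begin{theorem}[Ill-posedness for general vorticity]\label{ill}
Let $\gamma>1$ and $a+4<s\le a+5$, and let $r_0=1-|x|^2$ on the unit ball $\Omega$. For all $\ve>0$ and $M$ there is $W\in C_c^\infty(\Omega;\R^3)$ with $\|(0,W)\|_{\cH^s}\le\ve$ such that no admissible weak solution with data $(r_0,W)$ belongs to $\bH^s(M)$ for all $t\in[0,\ve]$.
\end{theorem}

Hence, for $s>a+4$, local existence with continuous dependence holds on all of $\bH^s$ if and only if $s>a+5$.

\begin{remark}
Let $\gamma=2$. The energy of Coutand and Shkoller \cite{CS} has the derivative count of $s=8$, with $\Gamma(t)$ of class $H^{7/2}$. The range of \cite{IT} is $s>6$, with $\Gamma(t)$ better than $H^{5/2}$. Theorem \ref{main} needs $s>23/4$, with $\Gamma(t)$ better than $H^{19/8}$.
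\end{remark}

\begin{remark}
We do not claim that $a+\frac{19}4$ is optimal for H\"older vorticity. For the linearized half-space model, Avadanei \cite{Av1} showed that the $L^2_tL^\infty_x$ bound for $\nabla v$ fails when $s<a+\frac92$. This makes $a+\frac92$ the natural limit of the Strichartz method. The range $a+\frac92<s\le a+\frac{19}4$ remains open, even for irrotational data.
\end{remark}

\subsection{History of prior results}
\subsubsection{The physical vacuum problem}
After the a priori estimates of \cite{CLS}, local solutions in 3-D were constructed by Coutand and Shkoller \cite{CS} and by Jang and Masmoudi \cite{JM}. The uniqueness statement of \cite{CS} needs more regularity than its existence statement; uniqueness of classical solutions was studied further in \cite{LXZ}. Ifrim and Tataru \cite{IT} proved Hadamard well-posedness for $s>a+5$, and uniqueness among solutions with, roughly, $(\nabla r,\nabla v)\in L^1_t(C^{1/2}\times L^\infty)$. To our knowledge this is the best previous result, and we use its smooth solutions and energy estimates.

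Avadanei \cite{Av1,Av2} asked whether dispersion lowers this threshold. He proved linear Strichartz estimates for the half-space model and for an explicit spherical flow, together with counterexamples. Those papers do not treat the nonlinear problem. Weak--strong uniqueness with vacuum was proved in \cite{GJW}, assuming among other things that a negative power of the density is integrable and that the velocity is pressureless in the vacuum.

\subsubsection{Rough solutions in other settings}
For quasilinear waves, Bahouri and Chemin \cite{BC} and Tataru \cite{Ta} gained a quarter of a derivative by summing Strichartz estimates over short time intervals, and we use that idea. The sharp result there is \cite{ST}. For compressible flow without vacuum and with smoother vorticity see \cite{DLMS,Wa,AZ}, and for water waves see \cite{ABZ,Ai}. Theorem \ref{ill} adapts two mechanisms from incompressible flow. One is the shear flow of \cite{DM,BT}. The other is the multiscale hyperbolic flow of \cite{BL,EJ,JK}, with a Biot--Savart identity in the spirit of \cite{KS}.

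\subsection{Outline of the paper and our methodology}
As in \cite{IT}, we regularize the data at frequencies $\la=2^j$ and study differences of consecutive smooth solutions. Section \ref{sec:not} sets up the norms and a regularization which commutes with the curl. Section \ref{sec:rel} extends a solution into the vacuum accurately enough for the relative energy method. Section \ref{sec:flat} proves a Strichartz estimate on the half-space, and Section \ref{sec:ell} recovers $\nabla v$ from $\curl v$ and $D_t\nabla r$.

The central step is in Section \ref{sec:est}. For times of length $\la^{-1/2}$, and in Lagrangian boxes of side $\la^{-1}$, the enthalpy difference solves the half-space equation up to acceptable errors. This gains a factor $\la^{-1/4}$ over Sobolev embedding. The two theorems are proved in Sections \ref{sec:proof} and \ref{sec:ill}.

\section{Notation and weighted spaces}\label{sec:not}

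\subsection{Conventions}
Implicit constants may depend on $\gamma,s,\alpha,M$ and on the number of derivatives taken, but not on $\la=\la_j=2^j$ or on $T\le1$. The exponent $\epsilon>0$ is arbitrarily small. Fix an even integer $m\ge4s+4$. For Theorem \ref{main}, also fix $\sigma>0$ with
\begin{equation}\label{sigma}
s\ge a+5-\sigma,\qquad \sigma+2\alpha<\tfrac14 .
\end{equation}
Since $\cH^s=(\cH^0,\cH^m)_{s/m,2}$ (see \cite[Section 2]{IT}), we have
\begin{equation}\label{J}
\Bigl\|\sum_jU_j\Bigr\|_{\cH^s}^2\lesssim\sum_j\bigl(\la_j^s\|U_j\|_{\cH^0}+\la_j^{s-m}\|U_j\|_{\cH^m}\bigr)^2 .
\end{equation}
For $u_0\in\bH^s(M)$ the numbers
\begin{equation}\label{cj}
c_j=\la_j^{-1}+\la_j^s\inf_{u_0=f+g}\bigl(\|f\|_{\cH^0}+\la_j^{-m}\|g\|_{\cH^m}\bigr)
\end{equation}
satisfy $\sum c_j^2\lesssim1$ and $c_{j+1}\approx c_j$.

All our domains have bounded geometry, with $r$ bounded in $C^{1+\beta}$ for some $\beta>0$. We can therefore fix a smooth bounded vector field $\nu$ such that, near $\Gamma$, the inward signed distance grows at least at unit rate along each ray $t\mapsto x+t(\nu(x)+y)$, $|y|\le1$. The same $\nu$ serves for small Lipschitz deformations of $\Omega$.

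\subsection{Norms at frequency $\la$}
Set
\[
d_\la=d+\la^{-2},\qquad \ell=d_\la^{1/2}/\la,\qquad \delta=\la^{-5/2},
\]
and let $O$ be the $2\delta$-neighborhood of $\Omega$. Then $\la^{-2}\le\ell\le d_\la$, and both $\ell$ and $d_\la$ are essentially constant on balls $B(x,C\ell(x))$. Define
\[
f^{[k]}(x)=\sum_{i\le k}\ell(x)^i\sup_{O\cap B(x,\ell(x))}|\nabla^if| ,\qquad \|f\|_{\la,k}^2=\int_Od_\la^{a-1}(f^{[k]})^2dx .
\]
For $U=(q,w)$ let
\[
\|U\|_{\la,k}^2=\int_Od_\la^{a-1}\bigl((q^{[k]})^2+d_\la(w^{[k]})^2\bigr)dx .
\]
Enlarging the balls by a fixed factor gives equivalent norms. We write $f\in S(N)$ if $|\nabla^kf|\lesssim_kN\ell^{-k}$ for all $k$. Directly from the definition,
\begin{equation}\label{point}
\ell^k\bigl(|\nabla^kq|+d_\la^{1/2}|\nabla^kw|\bigr)\lesssim\la^{a+2}(\la^2d_\la)^{-\frac a2-\frac14}\|U\|_{\la,k}.
\end{equation}
Suppose that $\Omega'\subset O$ has bounded geometry and that its boundary is within $2\delta$ of $\Gamma$. The $(a-1)$-th power of the distance to $\p\Omega'$ has mean $O(d_\la^{a-1})$ on $B(x,\ell(x))$. Hence
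\begin{equation}\label{back}
\|U\|_{\cH^n(\Omega')}\lesssim\la^n\|U\|_{\la,n}\qquad(n\ge0\text{ even}).
\end{equation}

Call $f$ \emph{tame} if $\|f\|_{C^n(O)}\lesssim_n\la^{2n+C}$ for all $n$, with $C$ independent of $n$. For tame $f$, any $k,L$, and any $K\ge5$, there is $n$ such that
\begin{align}
|\nabla^kf(x)|&\lesssim\sum_{i=1}^n|\nabla^kf(x+iK\delta\nu(x))|+\la^{-L}\qquad(x\in O\text{ near }\Gamma),\label{extra}\\
\|\nabla^kf\|_{L^\infty(O)}&\lesssim\la^{2k+\epsilon}\|f\|_{L^\infty(O)}+\la^{-L}.\label{landau}
\end{align}
The first bound holds because the $n$-th difference of $\nabla^kf$ with step $K\delta\nu(x)$ is $O(\la^{2k+C-n/2})$. The second follows from $\|\nabla^kf\|_\infty\lesssim h^{-k}\|f\|_\infty+h^{n-k}\|\nabla^nf\|_\infty$ with $h=\la^{-2-\epsilon/k}$.

\begin{lemma}\label{lowhigh}
Let $U=(q,w)$ be tame and $\mu\ge\la^{-s-1}$. Set
\[
G_n=1_{\{d\ge\la^{-2}\}}d^{\,a-1}(q^2+d|w|^2)+1_{\{d\ge3\delta\}}\la^{-2n}d^{\,n+a-1}(|\nabla^nq|^2+d|\nabla^nw|^2).
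\]
If $\int G_n\lesssim_n\mu^2$ for all large even $n$, then $\|U\|_{\la,k}\lesssim_k\mu$ for all $k$.
\end{lemma}

\begin{proof}
Let $d(x)\ge3\delta$. The ball $B_x=x+\ell(x)(\nu(x)+B(0,1))$ lies in $\{d\ge\la^{-2}\}$. On the convex hull $C_x$ of $x$ and $B_x$ we have $d(y)\ge3\delta$ and $d(y)\gtrsim d_\la(x)|x-y|/\ell(x)$. The averaged Taylor formula gives
\[
\ell^k|\nabla^kf(x)|\lesssim\ell^{-3}\int_{B_x}|f|+\ell^k\int_{C_x}|x-y|^{n-k-3}|\nabla^nf(y)|\,dy .
\]
For $n>2k+a+3$, the Cauchy--Schwarz inequality yields
\[
d_\la^{a-1}\ell^{2k}\bigl(|\nabla^kq|^2+d_\la|\nabla^kw|^2\bigr)(x)\lesssim\ell^{-3}\int_{B(x,C\ell)}G_n .
\]
By \eqref{extra}, this holds for all $x\in O$, up to an error $\la^{-L}$. Take local suprema and integrate.
\end{proof}

\subsection{Smoothing the initial data}
Choose $\varphi\in C_c^\infty((1,2)\times B(0,1))$ with integral one and vanishing moments of orders $1,\dots,m$. Given a positive function $h$ with $|\nabla^kh|\lesssim h^{1-k}$, set
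\[
\Phi(x)=x+h(x)(y_0\nu(x)+y),\qquad \Psi_hf=\int\Phi^*f\;\varphi(y_0,y)\,dy_0\,dy,
\]
where $f$ is a function or a differential form. The operator $\Psi_h$ commutes with the exterior derivative. By the moment conditions, it reproduces functions and $1$-forms which are polynomials of degree less than $m$, as well as constant $2$-forms. Changing variables in $y$ shows that
\begin{equation}\label{kernel}
|\nabla^k\Psi_hf(x)|\lesssim h^{-k-3}\int_{K_x}|f| ,
\end{equation}
where $K_x$ is the convex set $\{x+t(\nu(x)+y):h\le t\le2h,\ |y|\le1\}$.

Let $h_j$ be a smooth function with $\ell\le h_j\lesssim\ell$, where $\ell$ is formed from $\Omega_0$ and $\la_j$. Regarding $v_0$ as a $1$-form, set
\[
u_0^j=\Psi_{h_j}u_0,\qquad \Omega_0^j=\{r_0^j>0\}.
\]
Both $u_0^j$ and $u_0^{j+1}$ are defined on a $c\la^{-2}$-neighborhood of $\Omega_0$. In the next lemma this neighborhood replaces $O$.

\begin{lemma}\label{data}
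For $u_0\in\bH^s(M)$ as in Theorem \ref{main} and $j\ge j_0(M)$,
\begin{equation}\label{databd}
\|u_0^{j+1}-u_0^j\|_{\la,k}\lesssim c_j\la^{-s},\qquad \|u_0^j\|_{\cH^n(\Omega_0^j)}\lesssim c_j\la^{n-s}\quad(n\ge m\text{ even}).
\end{equation}
The domains $\Omega_0^j$ are smooth, with uniformly bounded geometry, and $\Gamma_0^j$ is within $C\la^{\sigma-3}$ of $\Gamma_0$. Moreover $\|u_0^j\|_{C^{5/4}\times C^{3/4}}+\|\curl v_0^j\|_{C^\alpha}\lesssim1$.
\end{lemma}

\begin{proof}
Take a nearly optimal splitting $u_0=f+g$ in \eqref{cj}. Enlarge $K_x$ to a truncated cone which serves for both $h_j$ and $h_{j+1}$; on it, $d\approx d_\la(x)$. Componentwise, there is a polynomial $P$ of degree less than $m$ with
\[
\|u_0-P\|_{L^2(K_x)}\lesssim\|f\|_{L^2(K_x)}+\ell^m\|\nabla^mg\|_{L^2(K_x)} .
\]
Apply \eqref{kernel} to $u_0-P$. This bounds $\ell^k\nabla^k(u_0^{j+1}-u_0^j)$ for all $k$, and $\ell^n\nabla^nu_0^j$ for $n\ge m$. Squaring and integrating gives \eqref{databd}; the lower-order terms in $\cH^n$ are handled by Hardy's inequality and $|u_0^j|\lesssim1$.

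By \eqref{point},
\[
|\nabla^k(r_0^{j+1}-r_0^j)|\lesssim\la^{\sigma-3+2k},\qquad|\nabla^k(v_0^{j+1}-v_0^j)|\lesssim\la^{\sigma-2+2k}.
\]
Summing gives the H\"older bounds for $u_0^j$, and shows that $r_0^j-r_0=O(\la^{\sigma-3})$ and $\nabla(r_0^j-r_0)=O(\la^{\sigma-1})$. The geometric statements follow.

Finally, $\omega_0^j=\curl v_0^j$ is the average of the $2$-form $\omega_0=\curl v_0$, which we extend to $C^\alpha(\R^3)$. Applying \eqref{kernel} to $\omega_0-\omega_0(x)$ gives $|\omega_0^j-\omega_0|\lesssim\ell^\alpha$ and $|\nabla\omega_0^j|\lesssim\ell^{\alpha-1}$. These bound $\omega_0^j$ in $C^\alpha$.
\end{proof}

\subsection{Smooth solutions}
Write $B(t)=1+\|\nabla v\|_{L^\infty}+\|\nabla r\|_{C^{1/2}}$. We use the following form of \cite[Theorems 2--4]{IT}.

\begin{theorem}[Ifrim--Tataru]\label{IT}
Smooth physical vacuum data have a smooth local solution. It continues as long as $B$ is integrable and both the geometry and $\|u\|_{C^{1+\beta}\times C^{1/2+\beta}}$ stay bounded, for some $\beta>0$. For even $n$,
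\[
\|u(t)\|_{\cH^n}\le C\exp\Bigl(C\int_0^tB\Bigr)\|u(0)\|_{\cH^n},
\]
where $C$ depends only on $n,\gamma,\beta$ and these bounds.
\end{theorem}

The H\"older bound makes the control parameter $A$ of \cite{IT} small on balls of a fixed radius, and our $B$ dominates theirs.

\section{The relative energy and weak--strong uniqueness}\label{sec:rel}

Let $P(R)=(\kappa R_+/\gamma)^{a+1}$, so that $\rho=P'(r)$. The function
\[
e(\rho,R)=a\rho^\gamma-\rho R+P(R)
\]
is nonnegative and vanishes only when $\rho=P'(R)$. For $R<0$ it equals $a\rho^\gamma+\rho|R|$.

A \emph{test pair} is a continuous $(R,V)$ on $[0,T]\times\R^3$, equal to $(-1,0)$ for large $|x|$, with $\nabla_{t,x}(R,V)\in L^1_tL^\infty_x$. Its residuals are
\[
\cR_1=R_t+V\cdot\nabla R+\kappa R\dv V,\qquad \cR_2=V_t+V\cdot\nabla V+\nabla R .
\]
For an admissible weak solution $(\rho,v)$, set $\cE=\int\frac12\rho|v-V|^2+e(\rho,R)$. We follow the method of Dafermos \cite{Da}. Test \eqref{euler} with $\frac12|V|^2-R$ and $-V$, which is justified by mollification. Then add the energy inequality and use $\kappa RP'(R)=\gamma P(R)$. This gives
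\begin{multline}\label{rel}
\cE(t)-\cE(0)\le\int_0^t\!\!\int\Bigl[-\rho(v-V)\otimes(v-V):\nabla V-\kappa e\dv V\\
+\rho(V-v)\cdot\cR_2+(P'(R)-\rho)\cR_1\Bigr].
\end{multline}

\begin{proposition}\label{stab}
Let $u$ solve \eqref{rv} with $B\in L^1(0,T)$, and with data of bounded geometry which are bounded in $C^{1+\beta}\times L^\infty$. Suppose that its flow map $\eta$ satisfies
\begin{equation}\label{close}
|\eta-x|+|\nabla\eta-I|+|\nabla r\circ\eta-\nabla r_0|\le\ve_0
\end{equation}
for a small constant $\ve_0$. Then $u$ extends to a test pair with $|\nabla V|\lesssim B$ such that, outside $\overline{\Omega(t)}$,
\begin{equation}\label{res}
R<0,\qquad|\cR_1|\lesssim B|R|,\qquad|\cR_2|\lesssim B|R|^{1/2}.
\end{equation}
Every admissible weak solution then satisfies $\cE(t)\le\exp(C\int_0^tB)\,\cE(0)$. In particular, it equals $u$ if it has the same data.
\end{proposition}

\begin{proof}
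Outside $\Omega_0$, let $h$ be a smooth function comparable to the distance to $\Omega_0$, and so large that $K_x\subset\Omega_0$. Let $E$ be the identity in $\Omega_0$, and $\Psi_h$, acting componentwise, in a thin exterior collar. This operator does not depend on $t$. By \eqref{kernel} it is bounded on Lipschitz functions, so $\bar\eta=E\eta$ is bi-Lipschitz and close to the identity. Define
\[
R\circ\bar\eta=E(r\circ\eta),\qquad V\circ\bar\eta=E(v\circ\eta)=\p_t\bar\eta .
\]
Then $|\nabla V|\lesssim B$.

Fix $x$ in the collar, a nearest point $p\in\Gamma_0$, and $N=\nabla r(t,\eta(t,p))$. At $\bar\eta(t,x)$, the equations and \eqref{kernel} give
\begin{align*}
R_t+V\cdot\nabla R&=-\kappa E((r\dv v)\circ\eta)=O(Bh),\\
V_t+V\cdot\nabla V&=-E(\nabla r\circ\eta)=-N+O(Bh^{1/2}).
\end{align*}
The function $g=r\circ\eta-N\cdot(\eta-\eta(p))$ is $O(Bh^{3/2})$ on $K_x$, and
\[
R\circ\bar\eta=N\cdot(\bar\eta-\eta(p))+Eg .
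\]
Hence $\nabla R=N+O(Bh^{1/2})$. By \eqref{close} we also have $g=O((\ve_0+h^\beta)h)$ on $K_x$. Since $x-p$ is an outward normal and $N$ is close to $\nabla r_0(p)$, it follows that $R\approx-h$. This proves \eqref{res} in the collar. Glue $(R,V)$ to $(-1,0)$ with a fixed cutoff. In the gluing region $R\approx-1$ and the residuals are $O(B)$.

The residuals vanish in $\Omega(t)$. Outside it, \eqref{res} bounds the last two terms in \eqref{rel} by $CB(\rho|v-V|^2+\rho|R|)$. Gronwall's inequality completes the proof.
\end{proof}

\section{A Strichartz estimate on the half-space}\label{sec:flat}

Write $y=(y',z)\in\R^2\times[0,\infty)$ and $L=z\Delta+a\p_z$. The mode decomposition used below, and the non-endpoint Strichartz estimates for $L$, are in \cite{Av1}. We need the 3-D endpoint up to a logarithm, so we give a proof. Here $\|\cdot\|_{\la,k}$ is formed on the half-space, with $d=z$.

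\begin{lemma}\label{flat}
Let $c\approx1$, $\la\ge2$, $|I|\le1$, and $t_0\in I$. Let $\phi,\zeta$ be smooth up to $z=0$ and compactly supported, with $\phi_t=\zeta+F_1$ and $\zeta_t=cL\phi+F_2$. Then for some $k=k(a)$,
\begin{multline*}
\|\phi\|_{L^2(I;L^\infty)}+\la^{-1}\|\zeta\|_{L^2(I;L^\infty)}\lesssim\la^{a+\frac32}\log\la\,\Bigl(\|\phi(t_0)\|_{\la,k}+\la^{-1}\|\zeta(t_0)\|_{\la,k}\\
+\int_I\bigl(\|F_1\|_{\la,k}+\la^{-1}\|F_2\|_{\la,k}\bigr)dt\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
\step{Step 1. The modes.}
For $\xi\in\R^2\setminus0$, the normalized Laguerre functions $e_n(z;\xi)\propto e^{-|\xi|z}L_n^{(a-1)}(2|\xi|z)$ form an orthonormal basis of $L^2(z^{a-1}dz)$. They solve
\begin{equation}\label{lag}
-(z^ae_n')'+z^a|\xi|^2e_n=(2n+a)|\xi|\,z^{a-1}e_n .
\end{equation}
Let $H$ be the self-adjoint operator on $L^2(z^{a-1}dy)$ which multiplies $e^{iy'\cdot\xi}e_n$ by $(2n+a)|\xi|$. Integration by parts shows that $H=-L$ on functions as in the lemma.

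Suppose that $1\le(2n+a)|\xi|\le4$, and put $N=n+1$. By \eqref{lag},
\[
\int z^a|e_n'|^2dz\lesssim1,\qquad\int z^ae_n^2\,dz\lesssim N^2 .
\]
With $\theta=\min\{a,\frac12\}$, H\"older's inequality gives
\[
\int_1^\infty z^{-a}e_n^2\,dz\le\int z^{a-1}z^{1-2\theta}e_n^2\,dz\lesssim N^{2-4\theta}.
\]
Integrating \eqref{lag} from $0$ gives a Volterra equation with bounded coefficients. Thus $|e_n|+|e_n'|\lesssim|e_n(0)|$ on $[0,1]$, and $e_n/e_n(0)\ge\frac12$ on a fixed interval. The normalization then gives $|e_n(0)|\lesssim1$.

\step{Step 2. Unit frequency.}
Let $f$ have $H$-spectrum in $[1,4]$. Let $f_n(\xi)$ be its coefficients and $\phi_n$ the $n$-th mode of $e^{it\sqrt H}f$. For fixed $z$, both $\phi_n$ and $\p_z\phi_n$ evolve by $e^{it\sqrt{(2n+a)|D'|}}$ on $\R^2$.

The Hessian of $|\xi|^{1/2}$ is nondegenerate. So at unit frequency the kernel of $e^{it|D'|^{1/2}}$ is $O((1+|t|)^{-1})$. The $TT^*$ argument and rescaling by $2n+a$ give, for $i=0,1$,
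\[
S_i(z):=\|\p_z^i\phi_n(\cdot,z)\|_{L^2([-T,T];L^\infty(\R^2))}\lesssim N^{-1}\log^{1/2}(2+T)\,\|f_n\,\p_z^ie_n(z;\cdot)\|_{L^2_\xi}.
\]
By the fundamental theorem of calculus in $z$ and Step 1,
\begin{align*}
\|\phi_n\|_{L^2L^\infty}^2&\lesssim\Bigl(S_0(0)+\int_0^1S_1\Bigr)^2+\Bigl(\int_1^\infty z^{-a}S_0^2\Bigr)^{1/2}\Bigl(\int_1^\infty z^aS_1^2\Bigr)^{1/2}\\
&\lesssim N^{-1-2\theta}\log(2+T)\,\|f_n\|_{L^2}^2 .
\end{align*}
Summing in $n$ by Cauchy--Schwarz, we get $\|e^{it\sqrt H}f\|_{L^2L^\infty}\lesssim\log^{1/2}(2+T)\|f\|_{L^2(z^{a-1})}$.

\step{Step 3. Summation.}
Rescale $(t,y)\mapsto(\mu t,\mu^2y)$. For data with spectrum in $[\mu^2,4\mu^2]$, the constant on $I$ becomes $\mu^{a+3/2}\log^{1/2}(2+\mu)$. Apply this to the dyadic pieces in Duhamel's formula. The factor $\mu^{-1}$ coming from $\sin(t\sqrt{cH})/\sqrt{cH}$ is summable as $\mu\to0$. For $\mu\ge\la$ use
\[
\|(1+\la^{-2}H)^if\|_{L^2(z^{a-1})}\lesssim\|f\|_{\la,2i}
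\]
with $2i>a+3$.
\end{proof}

\section{An elliptic-type estimate for the velocity}\label{sec:ell}

Define
\begin{equation}\label{Y}
Y=-\kappa\nabla(r\dv v)-(\nabla v)^T\nabla r,\qquad((\nabla v)^T\nabla r)_i=\p_iv^k\p_kr .
\end{equation}
For solutions of \eqref{rv}, $Y=D_t\nabla r$. The next proof uses Simon's scaling method \cite{Si}; related Liouville theorems are in \cite{STV}.

\begin{lemma}\label{schauder}
Let $r,v$ be smooth on $\overline\Omega$, with the geometry and $\|r\|_{C^{1+\alpha}}$ bounded. Then
\[
\|\nabla v\|_{C^\alpha}\lesssim\|Y\|_{C^\alpha}+\|\curl v\|_{C^\alpha}+\|v\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
By interpolation we may replace $\|v\|_{L^\infty}$ by $\|\nabla v\|_{L^\infty}$. If the estimate fails, there is a sequence, whose index we suppress, with $[\nabla v]_\alpha=1$ and with the right side tending to zero. Choose $x,x'$ with $|\nabla v(x)-\nabla v(x')|\ge\frac12h^\alpha$, where $h=|x-x'|$. Then $h\to0$.

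Pass to a subsequence. If $d(x)/h\to\infty$, let $p=x$; otherwise let $p\in\Gamma$ be nearest to $x$. The fields
\[
h^{-1-\alpha}\bigl(v(p+hy)-v(p)-h\nabla v(p)y\bigr)
\]
converge locally in $C^1$, on $\R^3$ or on a closed half-space. The limit $V$ is curl-free and not affine, with $V(0)=0$, $\nabla V(0)=0$, and $[\nabla V]_\alpha\le1$.

By \eqref{Y},
\begin{equation}\label{Gid}
\kappa r\nabla\dv v=-Y-(\nabla v)^T\nabla r-\kappa(\dv v)\nabla r .
\end{equation}
The right side is bounded in $C^\alpha$, and the left side vanishes on $\Gamma$. Hence $|\nabla\dv v|\lesssim d^{\,\alpha-1}$. In the first case this forces $\dv V=0$. Then $V$ is harmonic with subquadratic growth, hence affine, a contradiction.

In the second case, rotate so that $\nabla r(p)$ points along $e_3$. Subtract from \eqref{Gid} its value at $p$ and divide by $h^\alpha$. The increments of $Y$ and $\nabla r$ disappear in the limit, leaving $\nabla(\kappa z\dv V+V^3)=0$. Thus $V=\nabla\phi$, where $L\phi=0$ and $|\phi|\lesssim|y|^{2+\alpha}$.

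After mollification in $y'$, all tangential derivatives of $\phi$ solve the same equation. Caccioppoli's inequality has no boundary term, because $z^a$ vanishes at $z=0$. Iterating it on half-balls $B^+_\varrho$ gives
\[
\int_{B_\varrho^+}z^a|\nabla_{y'}^k\phi|^2\lesssim\varrho^{\,a+7+2\alpha-2k}\to0\qquad(\varrho\to\infty)
\]
for large $k$. So $\phi$ is a polynomial in $y'$, and its degree is at most two by the growth bound. The coefficients $\phi_*(z)$ of the nonconstant monomials solve $(z^a\phi_*')'=0$ and are therefore constant. The remaining coefficient solves $(z^a\phi_0')'=Cz^a$ and is quadratic. Hence $V$ is affine, again a contradiction.
\end{proof}

\section{$j$-independent estimates for the regularized solutions}\label{sec:est}

\subsection{Assumptions on a priori bounds}
Let $u^j$ be the smooth solution with data $u_0^j$. Set
\[
\cB_j=\|\nabla v^j\|_{C^\alpha}+\|\nabla r^j\|_{C^{1/2+\alpha}}+\|Y^j\|_{C^\alpha},
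\]
with norms on $\Omega^j(t)$. Fix $J>j_0$. Assume that $u^{j_0},\dots,u^J$ exist on $[0,T]$ and that
\begin{gather}
\int_0^T\cB_j^2\,dt\le1\qquad(j\le J),\label{H1}\\
\text{the signed distances to $\Gamma^j(t)$ and $\Gamma^{j+1}(t)$ differ by at most $\delta_j$}\quad(j<J).\label{H2}
\end{gather}
We will improve both bounds by taking first $j_0$ large and then $T$ small, independently of $J$.

Along the flow $\eta$ of $v=v^j$,
\[
r\circ\eta=r_0(\det\nabla\eta)^{-\kappa},\qquad\p_t(\nabla r\circ\eta)=Y\circ\eta,\qquad\p_t(v\circ\eta)=-\nabla r\circ\eta .
\]
Also $\eta^*\omega=\omega_0$ for the vorticity $2$-form. By \eqref{H1}, $\|\eta-x\|_{C^{1+\alpha}}\lesssim T^{1/2}$. So for small $T$ the geometry stays bounded, \eqref{close} holds, and
\begin{equation}\label{basic}
\|r^j\|_{C^{1+\alpha}}+\|v^j\|_{C^{1/2+\alpha}}+\|\curl v^j\|_{C^\alpha}\lesssim1 .
\end{equation}
Theorem \ref{IT} and Lemma \ref{data} give
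\begin{equation}\label{high}
\|u^j(t)\|_{\cH^n}\lesssim_nc_j\la^{n-s}\qquad(n\ge m\text{ even}).
\end{equation}

At each fixed time, extend $u^j$ to a compactly supported function by Stein's operator \cite{St}, keeping the same name. By \eqref{high} and \eqref{embed}, the extension is tame. Set
\[
U^j=(q^j,w^j)=u^{j+1}-u^j ,
\]
and measure it on the neighborhood $O^j(t)$ of $\Omega^j(t)$. By \eqref{H2}, $O^j\subset O^i$ for $i<j$.

\subsection{Energy estimates for the differences}

\begin{proposition}\label{diff}
For $j<J$, all $k$, and $t\in[0,T]$, we have $\|U^j(t)\|_{\la,k}\lesssim_kc_j\la^{-s}$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{stab} to $u^j$, with $u^{j+1}$ as the weak solution. At $t=0$, the integrand of $\cE$ is supported in $\Omega_0^j\cup\Omega_0^{j+1}$. Since $E$ reproduces polynomials of degree less than $m$, the test pair differs there from the function $u_0^j$ of Lemma \ref{data} by at most
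\[
C\delta^m\|u_0^j\|_{C^m}\lesssim\la^{-m/2}\le(c_j\la^{-s})^2 .
\]
Taylor's formula for $P$ gives
\[
e(P'(r_0^{j+1}),r_0^j)\lesssim\bigl(d_\la^{a-1}+|r_0^{j+1}|^{a-1}\bigr)(r_0^{j+1}-r_0^j)^2 .
\]
As in \eqref{back}, it follows from \eqref{databd} that $\cE(0)\lesssim(c_j\la^{-s})^2$. The same bound then holds for $\cE(t)$.

By \eqref{H2}, $r^j\approx r^{j+1}\approx d$ on $\{d\ge3\delta\}$. Hence $\cE(t)$ controls the integral of the first term of $G_n$ in Lemma \ref{lowhigh}, and \eqref{high} controls that of the second.
\end{proof}

Put $\mu=\la^{\sigma-a-5}$, so that $c_j\la^{-s}\lesssim\mu$. By \eqref{point},
\begin{equation}\label{qw}
q^j\in S\bigl(\la^{\sigma-3}(\la^2d_\la)^{-1/4}\bigr),\qquad w^j\in S(\la^{\sigma-2}).
\end{equation}
Follow a line in the direction $\nu$ which meets both $\Gamma^j$ and $\Gamma^{j+1}$. At the inner of the two intersection points, one enthalpy vanishes and the other is comparable to the distance between the points. So the two boundaries are within $C\la^{\sigma-3}$ of each other. No constant so far depends on $j_0$. We fix $j_0$ so large that this improves \eqref{H2} by a factor of two. From now on constants may depend on $j_0$.

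Sum \eqref{qw} over $i<j$, using $\ell_i\gtrsim\ell_j$ and $\ell_i\ge\la_i^{-2}$. On $O^j$, for both $u=u^j$ and $u=u^{j+1}$, we obtain
\begin{equation}\label{symb}
\begin{gathered}
r\in S(d_\la),\qquad\nabla r\in S(1),\qquad\nabla^2r\in S(\la^{1+\sigma}),\\
\nabla v\in S(\la^\sigma),\qquad Y\in S(\la^{1+\sigma}d_\la^{1/2}).
\end{gathered}
\end{equation}

\subsection{Strichartz estimates for the differences}
Write $u=u^j$, $u'=u^{j+1}$, $U=(q,w)$, and $D_t=\p_t+v\cdot\nabla$, and set
\[
Z=-w\cdot\nabla r-\kappa r\dv w .
\]
Subtracting the two systems gives $D_tw=-\nabla q-w\cdot\nabla v'$ and
\begin{equation}\label{wave}
D_tq=Z+f_1,\qquad D_tZ=\kappa r\Delta q+\nabla r\cdot\nabla q+f_2
\end{equation}
in $\Omega^j\cap\Omega^{j+1}$, where
\begin{align*}
f_1&=-w\cdot\nabla q-\kappa q\dv v',\\
f_2&=(w\cdot\nabla v')\cdot\nabla r-w\cdot Y+\kappa r\bigl[\kappa\dv v\dv w+\dv(w\cdot\nabla v')+\p_iv^k\p_kw^i\bigr].
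\end{align*}
Use \eqref{qw}, \eqref{symb}, and $1\le d_\la/\ell=\la d_\la^{1/2}$. We find
\begin{equation}\label{src}
\la^{-1}\|Z\|_{\la,k}+\la^{-\sigma}\|f_1\|_{\la,k}+\la^{-1-\sigma}\|f_2\|_{\la,k}\lesssim\|U\|_{\la,k+1},
\end{equation}
and the same holds locally.

\begin{proposition}\label{strich}
$\ \|q\|_{L^2(0,T;L^\infty(O))}+\la^{-1}\|Z\|_{L^2(0,T;L^\infty(O))}\lesssim\la^{\sigma-\frac{13}4+\epsilon}$.
\end{proposition}

\begin{proof}
\step{Step 1. Reductions.}
Let $\tau=\la^{-1/2}$. By \eqref{point} and \eqref{src},
\[
|q|+\la^{-1}|Z|\lesssim\la^{\sigma-3}(\la^2d_\la)^{-1/4}.
\]
This proves the claim if $T<\tau$. It also proves it in the region $d\ge c\tau^2$. By \eqref{extra}, it remains to treat a layer $C\delta\le d\le c\tau^2$.

Divide $[0,T]$ into intervals $I$ of length between $\tau/2$ and $\tau$, and set $\ve_I=\int_I(1+\cB_j)\,dt$. By \eqref{H1},
\begin{equation}\label{epsI}
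\tau/2\le\ve_I\le2\tau^{1/2},\qquad\sum_I\ve_I^2\lesssim\tau .
\end{equation}
Choose $t_0\in I$ with $\tau\cB_j(t_0)\le2\ve_I$.

\step{Step 2. Lagrangian boxes.}
Let $x_0\in\Gamma^j(t_0)$. Use orthonormal coordinates centered at $x_0$ in which $\nabla r(t_0,x_0)=ge_3$; here $g\approx1$. Within distance $C\tau^2$ of $x_0$, the $C^{1/2}$ bound gives $\nabla r(t_0)=ge_3+O(\ve_I)$. Hence
\[
y'=x',\qquad z=(r(t_0,x)-K\delta)/g
\]
are coordinates covering the half-ball $\{|y|\le4\tau^2,\ z\ge0\}$. Let $X(t,y)$ be the position at time $t\in I$ of the particle of $v$ which has coordinates $y$ at time $t_0$. Integrating $\nabla v$ and $Y$ over $I$ gives
\begin{equation}\label{freeze}
\begin{gathered}
\nabla X=\mathrm{Id}+O(\ve_I),\qquad\nabla r\circ X=ge_3+O(\ve_I),\\
r\circ X=(gz+K\delta)(1+O(\ve_I)).
\end{gathered}
\end{equation}
For a large constant $K$, the image of $X$ lies in $\{d\ge3\delta\}$, where \eqref{wave} holds. Also $d_\la\circ X\approx z+\la^{-2}$.

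We have $\nabla X(t_0)\in S(1)$ by \eqref{symb}. Differentiate $\p_tX=v\circ X$ repeatedly and use $\tau\la^\sigma\le1$. Gronwall's inequality shows that $\nabla X(t)\in S(1)$ on $I$. So composition with $X$ respects our symbol classes and local norms.

Now interpolate, on half-balls of radius $\ell$, between \eqref{freeze} and these bounds at a high order. Since $\ve_I\gtrsim\la^{-1/2}$ and $\delta\lesssim\ve_I\la^{-2}$, we obtain
\[
\nabla X-\mathrm{Id},\ \ \nabla r\circ X-ge_3\in S(\la^\epsilon\ve_I),\qquad r\circ X-gz\in S(\la^\epsilon\ve_Id_\la).
\]
In the variables $(t,y)$ we therefore have $D_t=\p_t$ and
\[
\kappa r\Delta+\nabla r\cdot\nabla=\kappa gL+b_2:\nabla^2+b_1\cdot\nabla,
\]
with $b_2\in S(\la^\epsilon\ve_Id_\la)$ and $b_1\in S(\la^\epsilon\ve_Id_\la/\ell)$. Since $d_\la/\ell^2=\la^2$, the last two terms map $\|\cdot\|_{\la,k+2}$ to $\|\cdot\|_{\la,k}$ with norm $O(\la^{2+\epsilon}\ve_I)$.

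\step{Step 3. The estimate in one box.}
Let $\chi(y)$ be a cutoff at scale $\tau^2$, equal to $1$ for $|y|\le\tau^2$ and supported in $|y|\le2\tau^2$. On its support $d_\la\lesssim\tau^2$ and $\ell\lesssim\tau^2$. Thus $[L,\chi]=2z\nabla\chi\cdot\nabla+L\chi$ has norm $O(\la/\tau)$ between the same spaces.

Let $N_{x_0}(t)$ be the part of $\|U(t)\|_{\la,k+2}$ coming from the image of the half-ball under $X(t)$. Apply Lemma \ref{flat} to $\chi q\circ X$ and $\chi Z\circ X$. Using \eqref{src} and $\la^\sigma\le\tau^{-1}\lesssim\la\ve_I$, we get
\[
\|\chi q\circ X\|_{L^2(I;L^\infty)}+\la^{-1}\|\chi Z\circ X\|_{L^2(I;L^\infty)}\lesssim\la^{a+\frac32+\epsilon}\Bigl(N_{x_0}(t_0)+\la\ve_I\int_IN_{x_0}\,dt\Bigr).
\]

\step{Step 4. Summation.}
Let $x_0$ run over a maximal $c\tau^2$-separated subset of $\Gamma^j(t_0)$. At each $t\in I$ the boxes have bounded overlap, and the images of the sets $\{\chi=1\}$ cover the layer. In particular $\sum_{x_0}N_{x_0}(t)^2\lesssim\mu^2$.

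Bound the supremum over boxes by the square sum, and use Minkowski's inequality. The $L^2(I;L^\infty)$ norm on the layer is then at most $C\la^{a+3/2+\epsilon}(\la\tau\ve_I)\mu$. By \eqref{epsI}, $\sum_I(\la\tau\ve_I)^2\lesssim\la^{1/2}$. The total is $C\la^{a+7/4+\epsilon}\mu=C\la^{\sigma-13/4+\epsilon}$.
\end{proof}

\subsection{Closing the estimates}\label{closing}
By \eqref{Y}, \eqref{qw}, and \eqref{symb},
\[
Y'-Y-\nabla Z=(\nabla^2r)w-\kappa\nabla(q\dv v')-(\nabla v')^T\nabla q\in S(\la^{2\sigma-1}).
\]
For $i<j$ let $b_i=\|\nabla q^i\|_{C^{1/2+\alpha}}+\|Y^{i+1}-Y^i\|_{C^\alpha}$, with norms on $\Omega^j(t)\subset O^i(t)$. By \eqref{landau},
\[
b_i\lesssim\la_i^{3+2\alpha+\epsilon}\bigl(\|q^i\|_{L^\infty(O^i)}+\la_i^{-1}\|Z^i\|_{L^\infty(O^i)}\bigr)+\la_i^{2\alpha+2\sigma-1}.
\]
Proposition \ref{strich} and the pointwise bounds give
\[
\|b_i\|_{L^2(0,T)}\lesssim\min\{\la_i^{\sigma+2\alpha-\frac14+\epsilon},\ T^{1/2}\la_i\}.
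\]
By \eqref{sigma}, the sum over $i$ is $O(T^c)$ for some $c>0$. Thus $\nabla r^j$ and $Y^j$ are $O(T^c)$ in $L^2C^{1/2+\alpha}$ and $L^2C^\alpha$, respectively. Lemma \ref{schauder} and \eqref{basic} give $\|\nabla v^j\|_{C^\alpha}\lesssim1+\|Y^j\|_{C^\alpha}$. Hence
\[
\|\cB_j\|_{L^2(0,T)}\lesssim T^c ,
\]
which improves \eqref{H1} when $T$ is small.

\section{Proof of Theorem \ref{main} (The Main Result)}\label{sec:proof}

\subsection{A time of existence independent of $j$}
For each $J$, Lemma \ref{data} shows that \eqref{H1} and \eqref{H2} hold for a short time. We have improved both bounds for $T\le T(M)$, and Theorem \ref{IT} continues the solutions while they hold. By continuity, all the $u^j$ with $j\ge j_0$ exist on one interval $[0,T]$ and satisfy the estimates of Section \ref{sec:est}.

\subsection{The limit as $j\to\infty$, and uniqueness}
By \eqref{H2}, the domains converge to a domain $\Omega(t)\subset\bigcap_jO^j(t)$ of bounded geometry. By \eqref{qw}, $u^j$ converges on $\Omega(t)$ in $C^{5/4}\times C^{3/4}$, uniformly in $t$, to a limit $u$ with $u(0)=u_0$.

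The bounds \eqref{H1} and \eqref{basic} pass to the limit. Interpolation gives $\nabla v^j\to\nabla v$ in $L^2L^\infty$. So $u$ solves \eqref{rv}, is an admissible weak solution, and satisfies \eqref{close}. Proposition \ref{stab} proves (2).

Proposition \ref{diff} and \eqref{back} give $\|U^i\|_{\cH^n(\Omega(t))}\lesssim c_i\la_i^{n-s}$ for $n=0$ and $n=m$. By \eqref{J},
\begin{equation}\label{tail}
\|u(t)-u^j(t)\|_{\cH^s(\Omega(t))}^2\lesssim\sum_{i\ge j}c_i^2 .
\end{equation}
In particular $u(t)\in\bH^s(M')$.

\subsection{Continuity in time and in the data}
Let $u_{0,n}\to u_0$ and $t_n\to t$. The pairs $(\rho_n,\rho_nv_n)$ are uniformly H\"older continuous in space and time. Each subsequential limit is an admissible weak solution with data $u_0$. By (2), they converge uniformly to $(\rho,\rho v)$.

Let $c_{n,i}$ be the numbers \eqref{cj} for $u_{0,n}$. For smooth $\phi$,
\[
\sum_{i\ge j}c_{n,i}^2\lesssim\|u_{0,n}-\phi\|_{\cH^s(\Omega_{0,n})}^2+C_\phi\la_j^{-2}.
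\]
Hence $\vartheta_j^2=\limsup_n\sum_{i\ge j}c_{n,i}^2$ tends to zero as $j\to\infty$.

For fixed $j$, the extensions $u_n^j(t_n)$ are bounded in every $C^k(\R^3)$. Along a diagonal subsequence they converge smoothly to some $\phi_j$. By \eqref{tail},
\[
\limsup_n\|u_n(t_n)-\phi_j\|_{\cH^s(\Omega_n(t_n))}\lesssim\vartheta_j .
\]
Passing to the limit in the bounds for $U_n^i$ and using \eqref{J} also gives $\|u(t)-\phi_j\|_{\cH^s(\Omega(t))}\lesssim\vartheta_j$. Thus every subsequence of $u_n(t_n)$ has a further subsequence converging to $u(t)$, which proves (3). Taking $u_{0,n}=u_0$ gives continuity in time. \qed

\section{The case of general vorticity: proof of Theorem \ref{ill}}\label{sec:ill}

We may assume that $\ve\le1$. In each case we construct $W$, suppose that an admissible weak solution $u$ stays in $\bH^s(M)$ on $[0,\ve]$, and reach a contradiction.

\subsection{The case $a+4<s<a+5$}
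Let $\bar u$ be the smooth solution with data $(r_0,0)$, and let $(R,V)$ be its extension from Proposition \ref{stab}. Put $\beta=(s-a-3)/2\in(\frac12,1)$. We choose $K$ large, then $\theta$ small, and then $h$ small. Set
\[
l=\theta h,\qquad A=h^\beta\theta^sK^{-s/2},\qquad G=A/l .
\]
As $h\to0$, we have $G\to\infty$ and $A^2/h\to0$. We work on $0\le t\le t_*=K/G$.

\step{Step 1. An approximate solution.}
The field $S(\tau,\xi)=(\sin\xi_2,0,\sin(\xi_1-\tau\sin\xi_2))$ satisfies $S_\tau+S\cdot\nabla S=0$. It is the curl of
\[
\Theta=-(0,\cos(\xi_1-\tau\sin\xi_2),\cos\xi_2).
\]
Let $x_h(t)$ be a particle path of $\bar v$ starting at distance $h$ from the boundary, and let $\mathcal D=B(x_h(t),h/4)$. Let $\chi=\chi_0((x-x_h)/h)$ be supported in $\mathcal D$ and equal to $1$ on $\frac12\mathcal D$. With $\xi=(x-x_h)/l$, define
\[
W(t)=Al\,\bar\rho^{-1}\curl\bigl(\bar\rho\,\chi\,\Theta(\chi Gt,\xi)\bigr)=A\chi S(\chi Gt,\xi)+O_K(A\theta).
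\]
In the frame moving with $x_h$, the gradient and the time derivative of the remainder are $O_K(AG\theta/A)=O_K(G\theta)$ and $O_K(AG\theta)$, respectively.

The initial velocity is $W(0)$. Since $|\nabla^kW(0)|\lesssim Al^{-k}$, interpolation gives
\[
\|(0,W(0))\|_{\cH^s}\lesssim Ah^{-\beta}\theta^{-s}=K^{-s/2},
\]
which is at most $\ve$ for large $K$.

Use the test pair $(R,V+W)$. Since $\dv(\bar\rho W)=0$, the residual $\cR_1$ is unchanged. In $\mathcal D$ the leading part of $\cR_2$ is $AG\chi^2(S_\tau+S\cdot\nabla S)=0$. The terms involving $\bar v$ are $O_K(A/\theta)$, and the others are $O_K(AG\theta)$. So for $G\ge\theta^{-2}$,
\[
|\cR_2|\le C_KAG\theta\ \text{ in }\mathcal D,\qquad|\nabla W|\le C_KG .
\]

\step{Step 2. Stability.}
On $\mathcal D$ we have $R\approx h$, and convexity gives $\rho\lesssim h^a+e/h$. Thus
\[
\int_{\mathcal D}\rho|v-V-W||\cR_2|\le G\cE+C_KG\theta^2A^2(h^{a+3}+\cE/h).
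\]
Since $\cE(0)=0$, \eqref{rel} and Gronwall's inequality give $\cE(t_*)\le C_K\theta^2A^2h^{a+3}$.

The function $r$, extended by zero, is Lipschitz with a constant depending only on $M$. If $|r-R|\ge R/2$ at a point of $\mathcal D$, then $\cE\gtrsim h^{a+4}$, contradicting $A^2=o(h)$. Hence $r\approx d\approx h$ on $\mathcal D$, and
\begin{equation}\label{L2close}
\|v-\bar v-W\|_{L^2(\mathcal D)}\le C_K\theta Ah^{3/2}\qquad\text{at }t=t_* .
\end{equation}

\step{Step 3. Growth of the norm.}
Let $\triangle$ be the difference operator with step $(l/K)e_2$. We have
\[
\triangle^me^{i(\xi_1-K\sin\xi_2)}=e^{i(\xi_1-K\sin\xi_2)}\bigl[(e^{-i\cos\xi_2}-1)^m+O(K^{-1})\bigr],
\]
and $\triangle^m\bar v=O(h^m)=o(A)$. For small $\theta$, \eqref{L2close} therefore gives $\|\triangle^mv(t_*)\|_{L^2(\frac14\mathcal D)}\ge cAh^{3/2}$, with $c$ independent of $K$.

On the other hand, interpolation between $\cH^0$ and $\cH^m$ gives
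\[
\|\triangle^mv\|_{L^2(\frac14\mathcal D)}\lesssim h^{-(a+s)/2}(l/K)^s\|u\|_{\cH^s}\lesssim Ah^{3/2}K^{-s/2}.
\]
This is a contradiction for large $K$.

\subsection{The endpoint $s=a+5$}
Let $f$ be a smooth, nonconstant, nonincreasing function of $|x-e_3|$ which vanishes for $|x-e_3|\ge\frac14$. For a small power $h_0$ of $\frac14$ and a large $N$, set
\[
W=\sum_{k=1}^N\ve_kh_kf\Bigl(\frac{x+e_3}{h_k}\Bigr)e_3,\qquad h_k=4^{-k}h_0 ,
\]
where $\ve_k=\ve'N^{-1/2}$ for $k<N$ and $\ve_N=\ve'$. By \eqref{J}, $\|(0,W)\|_{\cH^{a+5}}\lesssim\ve'$. Fix $\ve'$ so that this norm is at most $\ve$. Constants below may depend on $M$ and $\ve$, but not on $N$ or $h_0$.

\step{Step 1. Consequences of the bound.}
By \eqref{embed}, $r$ is bounded in $C^{3/2}$ and $v$ in $C^{9/10}$. The first bound in \eqref{databd} does not use the vorticity hypothesis, so it applies to $u(t)$. With \eqref{point}, it gives
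\begin{equation}\label{bloch}
|\nabla^2v|\lesssim1+\sum_j\la_j^2(1+\la_j^2d)^{-7/4}\lesssim1/d .
\end{equation}
Hence $\|\nabla v\|_{L^\infty}\lesssim\log(2+\|u\|_{\cH^m})$. By Proposition \ref{stab}, $u$ equals the smooth solution while the latter exists. Theorem \ref{IT} and Gronwall's inequality for $\log(2+\|u\|_{\cH^m})$ then show that $u$ is smooth on $[0,\ve]$. By uniqueness it is axisymmetric without swirl.

From now on $R$ denotes the distance to the axis. The vorticity is $\omega e_\theta$, and $\omega/(\rho R)$ is transported by the flow. Initially $\omega=-\p_RW^3\ge0$, so $\omega\ge0$ at all times.

Move the origin to the boundary particle $p(t)$ which starts at $-e_3$. Write $z=x_3$ and $\tilde v=v-\dot p$. Near the origin $r=g(t)z+O(|x|^{3/2})$, with $g\approx1$. For dyadic $h\le h_*$, where $h_*$ depends only on $M$, write
\[
\nabla v(t,he_3)=S_h=\operatorname{diag}(-b_1,-b_1,b_3),\qquad\Sigma_h(t)=\int_0^t(b_1+b_3)\,dt' .
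\]
Integrating \eqref{bloch} gives $|S_h|\lesssim|\log h|$ and, for each fixed $C$,
\begin{equation}\label{affine}
\begin{aligned}
\tilde v(x)&=S_hx+O_C(h)&&\text{if }|x|\le Ch,\\
\nabla v(x)&=S_h+O_C(1)&&\text{if in addition }d(x)\ge h/C .
\end{aligned}
\end{equation}

\step{Step 2. A Biot--Savart identity.}
Set
\[
Q=z^2-\tfrac{a+1}2R^2,\qquad\psi=Q|x|^{-a-5},\qquad\mathbf A=\tfrac{a+3}2Rz^{a+1}|x|^{-a-5}e_\theta .
\]
Direct computation shows that $\curl\mathbf A=-z^a\nabla\psi$ for $z>0$, and that $z^aQ$ has mean zero on the upper unit hemisphere.

Let $\phi_h=\phi(|x|/h)$, where $\phi$ is nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Let $\chi_h=\phi_h-\phi_{h/2}\ge0$, and define
\[
J_h(V)=-\int_{z>0}V\cdot(\nabla\phi_h\times\mathbf A+z^a\psi\nabla\phi_h)\,dx .
\]
Since $\mathbf A$ vanishes at $z=0$, integration by parts gives
\begin{equation}\label{BS}
J_{h/2}(V)-J_h(V)=\int_{z>0}\chi_h\mathbf A\cdot\curl V+\int_{z>0}z^aV\cdot\nabla(\chi_h\psi).
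\end{equation}
For linear fields,
\[
J_h(S_hx)=c_0(b_1+b_3),\qquad c_0=\int_{S^2_+}\bigl(\tfrac{a+3}2R^2z^{a+2}+\tfrac2{a+3}z^aQ^2\bigr)\,dS>0 .
\]

Apply \eqref{BS} to $v_h(x)=\tilde v(x+Ch^{3/2}e_3)$. For large $C$, this field is defined on the half-ball of radius $2h$. The $C^{9/10}$ bound and \eqref{affine} give
\[
J_{h/2}(v_h)=J_{h/2}(v_{h/2})+O(h^{1/3}),\qquad J_h(v_h)=c_0(b_1+b_3)+O(1).
\]
The first term on the right of \eqref{BS}, which we call $I_h(t)$, is nonnegative.

For the last term we use conservation of mass. Let $g_*=(\kappa g/\gamma)^a$. Then $\int_{B(0,2h)}|\rho-g_*z_+^a|\lesssim h^{a+7/2}$, and $\int z_+^a\chi_h\psi=0$. Therefore
\[
\mathfrak n=\int\rho\chi_h\psi=O(h^{1/2}),\qquad\mathfrak m=\frac{\int\rho\phi_h}{\int z_+^a\phi_h}=g_*+O(h^{1/2}).
\]
The continuity equation gives $\dot{\mathfrak n}=\int\rho\tilde v\cdot\nabla(\chi_h\psi)$ and $|\dot{\mathfrak m}|\lesssim h^{-1/10}$. So the last term of \eqref{BS} equals
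\[
\dot{\mathfrak n}/\mathfrak m+O(h^{1/3})=\tfrac d{dt}(\mathfrak n/\mathfrak m)+O(h^{1/3}).
\]
Integrate in time and sum over dyadic scales. For $h''<h'\le h_*$ we obtain
\begin{equation}\label{mono}
c_0\bigl(\Sigma_{h''}(t)-\Sigma_{h'}(t)\bigr)=\sum_{h''<h\le h'}\int_0^tI_h\,dt'+O(1).
\end{equation}
Since $\Sigma_{h_*}=O(1)$, it follows that
\begin{equation}\label{order}
-C\le\Sigma_{h_k}\le\Sigma_{h_N}+C\qquad(k\le N).
\end{equation}

\step{Step 3. The motion of the vortex rings.}
Fix a compact set $\mathcal K$ with nonempty interior on which $\p_Rf<0$. Let $\Lambda$ be large, and let $h_0$ be small in terms of $\Lambda$. Suppose that $|\Sigma_{h_k}|\le\Lambda$ on $[0,t]$ for all $k$, and follow a particle starting in $h_k\mathcal K$.

While $R/h_k$ and $z/h_k$ lie in $[e^{-2\Lambda},e^{2\Lambda}]$, we have $d\approx z$ and $\rho\approx z^a$. By \eqref{affine},
\[
\frac{\dot R}R=-b_1+O_\Lambda(1),\qquad\frac{\dot z}z=b_3+O_\Lambda(1),\qquad\frac{\dot\rho}\rho=2b_1-b_3+O_\Lambda(1).
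\]
For $t\le t_\Lambda$, a small time independent of $N$, this gives $z/R\approx e^{\Sigma_{h_k}}$ and $R^2z^{a+1}\approx h_k^{a+3}$. Hence
\begin{equation}\label{traj}
z\approx h_ke^{2\Sigma_{h_k}/(a+3)},\qquad R\approx h_ke^{-(a+1)\Sigma_{h_k}/(a+3)},
\end{equation}
with constants independent of $\Lambda$. In particular, the particle does not leave the range above.

Transport of $\omega/(\rho R)$ gives $\omega/R\approx\ve_kh_k^{-1}(z/h_k)^a$ at the particle. On the other hand, $\omega$ vanishes on the axis, so \eqref{bloch} gives $\omega/R\lesssim1/z$. For $k=N$ we obtain $\ve'(z/h_N)^{a+1}\lesssim1$. By \eqref{traj}, $\Sigma_{h_N}\le C$, with $C$ independent of $\Lambda$.

By \eqref{order}, all the $|\Sigma_{h_k}|$ are then bounded independently of $\Lambda$. Fix $\Lambda$ larger than this bound. By continuity, these conclusions hold on all of $[0,t_\Lambda]$.

\step{Step 4. The contradiction.}
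On $[0,t_\Lambda]$, the images of the sets $h_k\mathcal K$ are disjoint. The $k$-th image has volume $\approx h_k^3$, and on it $\omega\approx\ve_k$ and $|\mathbf A|\approx h_k^{-3}$. The $\chi_h$ form a partition of unity, and the shifts $Ch^{3/2}$ are negligible at these scales.

For large $N$, each $k\le N/2$ therefore contributes at least $c\,\ve_k$ to $\sum_{h_N<h\le h_*}I_h$. By \eqref{mono},
\[
c\,t_\Lambda\,\ve'N^{1/2}\le C+c_0\Lambda ,
\]
which is false for large $N$. \qed

\end{document}
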